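# On the validity of the Poincaré lemma for $\bar\partial_M$

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification:* 32V05, 32W10, 35N15. *Key words:* Poincaré lemma, tangential Cauchy–Riemann complex, maximum sets.

## §1 Introduction

Our aim is to identify what obstructs the Poincaré lemma for $\bar\partial_M$ on a weakly pseudoconvex hypersurface, and to prove that lemma on CR manifolds that have no local embedding.

Let $M$ have CR dimension $n$. On an embedded hypersurface the lemma holds in degree $q$ under Kohn's condition $Y(q)$ [AH], [N]. It fails in degree $q$ where a Levi form is nondegenerate with $q$ positive eigenvalues [AFN]. Hill and Nacinovich [HN] extended the failure to degenerate Levi forms, provided the characteristic covector is *regular*. That hypothesis puts in $M$ a complex submanifold tangent to the Levi kernel. Without it they obtained only a bound on the size of the set where one can solve.

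Two questions remain. Is complex structure inside $M$ the real cause of failure at a degenerate point? And is the embedding needed for the positive result? The second gap is pointed out in [L]; failure on abstract manifolds is studied in [BHN3].

We treat the first question for all smooth pseudoconvex hypersurfaces, with no assumption on type or Levi rank. We count as a failure in degree $0$ the existence of a CR function that does not extend to the pseudoconvex side. Let $q<n$ be the lowest degree in which there is a failure on $M$. Our main result is that *the set where a closed $q$-form is not locally exact obeys the maximum principles of a complex variety of dimension $n-q$* (Theorem 5.1). It yields three necessary and sufficient conditions.

- If the Levi form has rank $q$ at $x_0$, the lemma fails at $x_0$ in degree $q$ if and only if the characteristic covectors there are regular. This is the converse of the main theorem of [HN] for pseudoconvex hypersurfaces (Theorem 5.3).
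- If $M$ is real analytic, the first degree of failure at $x_0$ is exactly $n-d$, where $d$ is the largest dimension of a complex variety in $M$ through $x_0$ (Theorem 5.4).
- The lemma holds at $x_0$ in all degrees below $n$ if and only if $x_0$ lies in no subset of $M$ with the local maximum property (Theorem 5.5).

As to the second question, we prove that *$Y(q)$ implies the Poincaré lemma in degree $q$ on every abstract CR manifold of hypersurface type, for $2\le q\le n-2$* (Theorem 7.1). This includes the nonembeddable structures of Jacobowitz and Treves. The proof uses Catlin's one-sided extension theorem.

Both parts rest on the lemma about supports in §2, whose proof adapts Hörmander's approximation argument [Hö]. For pseudoconvex domains, results close to that lemma are in [Br], [BH]. Sufficient conditions for local solvability on weakly pseudoconvex boundaries are in [N], [Sh], [MS], [BHN1]. The case of degree $0$ goes back to [BF], [T].

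The examples in §6 include a failure on a hypersurface that contains no complex curve. The limits of our results are stated at the end of §7.

## §2 A priori estimates

Let $W\subset\mathbb R^{2N}$ be open, and let $\rho\in C^\infty(W,\mathbb R)$ have $d\rho\ne0$ on $M=\{\rho=0\}$. Set
$$\Omega=\{\rho<0\},\qquad Z=\{\rho\le0\}.$$
We assume that $W$ carries a smooth almost complex structure and a smooth Hermitian metric, which are integrable and Kähler on $\Omega$. Until §7, $W$ will be open in $\mathbb C^N$ and the metric will be constant.

Let $\mu_d(\phi)$ be the sum of the $d$ smallest eigenvalues of the complex Hessian of $\phi$. We call $\phi$ *$d$-subharmonic* if $\mu_d(\phi)\ge0$; then $\mu_j(\phi)\ge\mu_d(\phi)$ for $j\ge d$. The function $\mu_d$ is superadditive. Thus the $d$-subharmonic functions form a convex cone, which contains the plurisubharmonic functions and is stable under composition with convex nondecreasing functions.

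Fix a smooth convex function $\gamma$ on $\mathbb R$ that vanishes exactly on $(-\infty,0]$ and has $\gamma'=1$ on $[1,\infty)$. We write $\|f\|_\phi^2=\int|f|^2e^{-\phi}dV$. The following is a version of Hörmander's theorem; see [Hö], [Ho].

**Lemma 2.1.** *Let $D\subset\Omega$ be open and relatively compact in $W$, with a smooth $d$-subharmonic exhaustion function. There is $c_0>0$ with the following property. If $\phi\in C^\infty(D)$, $\mu_d(\phi)\ge c_0$ and $j\ge d$, then every closed $(p,j)$-form $f$ with $\|f\|_\phi<\infty$ equals $\bar\partial v$ for some $v$ with $\|v\|_\phi\le\|f\|_\phi$.*

*Proof.* Apply the Morrey–Kohn–Hörmander formula on a smooth sublevel set of the exhaustion. In degree $j\ge d$ the boundary term is nonnegative. The interior terms are at least $(c_0-C)\|\cdot\|^2_\phi$, where $C$ depends only on a bound for the curvature on $\bar D$. With $c_0=C+1$ we obtain a solution with the stated bound on each such sublevel set. Pass to a weak limit. ∎

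**Lemma 2.2.** *Let $1\le d\le N-1$, let $B=\{b<0\}\Subset W$ with $b=|x-x_0|^2-r^2$, and let $D=\Omega\cap B$. Assume that $\inf_D\mu_1(b)>0$, and that $-\log(-\rho)+Cb$ is $d$-subharmonic on $D$ for some $C$.*

*Let $\Psi\ge0$ be bounded, smooth and $d$-subharmonic on $D$. Let $g$ be a smooth $(p,N-d)$-form on $W$, with compact support in $Z\cap B$, such that $\bar\partial g=0$ where $\Psi>0$.*

*If $V\Subset B$ is open and $\Psi>0$ on $\Omega\cap V$, then $g=\bar\partial h$ on $V$ for a smooth form $h$ on $V$ supported in $Z$.*

*Proof.* We first choose a weight. The function
$$\sigma=-\log(-\rho)-\log(-b)+Cb$$
is a $d$-subharmonic exhaustion of $D$, and $e^{-\sigma}$ is comparable to $|\rho|$ on the support of $g$. Set $F=(|g|/|\rho|+|\bar\partial g|)^2$. As $g$ is flat on $M$, there is an increasing sequence $t_k\ge k$ with $F\le e^{-k\sigma}$ where $\sigma\ge t_k$. Put
$$\phi=\sum_{k\ge1}\gamma(\sigma-t_k)+C'b,$$
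with $C'$ so large that $\mu_d(\phi)\ge c_0$. Then $Fe^\phi$ is bounded. On $\Omega\cap V$ we have $e^{-\phi}=O(|\rho|^k)$ for every $k$, while each derivative of $\phi$ is bounded by some negative power of $|\rho|$.

Let $\mathsf H^j$ be the Hilbert space of $(N-p,j)$-forms on $D$ with norm $\|\cdot\|_\phi$. The functional $\ell(f)=\int g\wedge f$ is bounded on $\mathsf H^d$.

Let $f\in\mathsf H^d$ be closed and let $\tau>0$. By Lemma 2.1, $f=\bar\partial v$ with $\|v\|_{\phi+\tau\Psi}\le\|f\|_{\phi+\tau\Psi}$. Since $\Psi$ is bounded, $v\in\mathsf H^{d-1}$. We may integrate by parts, because cutting off $g$ in $\{|\rho|<\varepsilon\}$ produces an error at most $C\int_{|\rho|<\varepsilon}|g||v|/|\rho|$, which tends to $0$. As $\Psi=0$ wherever $\bar\partial g\ne0$, we get
$$|\ell(f)|=\Big|\int\bar\partial g\wedge v\Big|\le C\|v\|_{\phi+\tau\Psi}\le C\|f\|_{\phi+\tau\Psi},$$
with $C$ independent of $\tau$. Letting $\tau\to\infty$ gives
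$$|\ell(f)|\le C\,\|1_{\{\Psi=0\}}f\|_\phi\qquad\text{for all closed } f\in\mathsf H^d. \tag{2.1}$$

By (2.1) and the Hahn–Banach theorem, there is $u\in\mathsf H^d$, vanishing where $\Psi>0$, such that $\ell-(\,\cdot\,,u)_\phi$ annihilates $\ker\bar\partial$. By Lemma 2.1 the operator $\bar\partial:\mathsf H^d\to\mathsf H^{d+1}$ has closed range. Hence there is $\theta$ in this range with
$$\ell(f)-(f,u)_\phi=(\bar\partial f,\theta)_\phi \tag{2.2}$$
for all $f$ in the domain of $\bar\partial$.

Define the $(p,N-d-1)$-form $h$ by the pointwise identity $h\wedge f'=\langle f',\theta\rangle e^{-\phi}dV$. Then $\int|h|^2e^\phi<\infty$. After a possible change of sign of $h$, equation (2.2) and the relation $\bar\partial\theta=0$ give
$$\bar\partial h=g,\qquad\bar\partial^*h=Ah\qquad\text{on }\Omega\cap V.$$
Here $\bar\partial^*$ is the unweighted formal adjoint, and $A$ is a bundle map depending linearly on $d\phi$.

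The system $(\bar\partial,\bar\partial^*)$ is elliptic, with coefficients smooth up to $M$. Apply its interior estimates repeatedly on balls of radius comparable to $|\rho|$. Each step loses only a power of $|\rho|$. On these balls the $L^2$ norm of $h$ and all norms of $g$ are $O(|\rho|^k)$ for every $k$. So $h$ is smooth, and all its derivatives are $O(|\rho|^k)$ for every $k$, locally uniformly in $V$. Extend $h$ by zero. ∎

## §3 Preliminaries on pseudoconvex hypersurfaces and notation

In §§3–6 we take $W\subset\mathbb C^N$, $N=n+1$, and assume that $M$ is *pseudoconvex*: the complex Hessian of $\rho$ is nonnegative on each holomorphic tangent space $H_xM$. Its kernel in $H_xM$ is denoted by $K_x$.

Since $M$ is embedded, it suffices to consider forms of type $(0,q)$. For $q\ge1$, let $\mathcal H^q$ be the $q$-th cohomology sheaf of $\bar\partial_M$ on smooth forms. The Poincaré lemma holds at $x_0$ in degree $q$ when $\mathcal H^q_{x_0}=0$. We let $\mathcal H^0$ be the sheaf of smooth CR functions, modulo boundary values of functions smooth on $Z$ and holomorphic in $\Omega$.

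For $U\subset W$ open, let $\mathcal F^j(U)$ be the Fréchet space of smooth $(0,j)$-forms on $U$ supported in $Z$. Their germs at points of $M$ form a fine sheaf $\mathcal F^j$ on $M$.

**Lemma 3.1.** *The cohomology sheaves of $(\mathcal F^*,\bar\partial)$ satisfy $\mathcal H^0(\mathcal F)=0$ and $\mathcal H^{q+1}(\mathcal F)\simeq\mathcal H^q$ for $q\ge0$.*

*Proof.* The first claim is the identity theorem. Let $\mathcal E_Z^*$ be the complex of germs of forms smooth on $Z$. The quotient $\mathcal E^*_Z/\mathcal F^*$ has the same cohomology as $\bar\partial_M$ [AH].

The complex $\mathcal E^*_Z$ is exact in positive degrees by Dufresnoy's theorem [D]. That theorem applies to $Z\cap\bar B$ for a small ball $B$: translating $\Omega$ outwards and enlarging $B$ gives pseudoconvex neighborhoods whose boundaries are at distance comparable to any small $\varepsilon$. The long exact sequence finishes the proof. ∎

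**Lemma 3.2.** *If $\mathcal H^j(\mathcal F)_{x_0}=0$, then every neighborhood $U$ of $x_0$ contains a neighborhood $V$ such that all closed elements of $\mathcal F^j(U)$ are exact in $\mathcal F^*(V)$.*

*Proof.* We argue as in [AFN]. Let $V_k\subset U$ be a basis of neighborhoods. The pairs $(g,h)$, with $g\in\mathcal F^j(U)$ closed, $h\in\mathcal F^{j-1}(V_k)$ and $\bar\partial h=g$ on $V_k$, form a Fréchet space. The projections of these spaces cover the closed forms. By the theorems of Baire and Banach, one projection is onto. ∎

The next lemma is a local form of a theorem of Diederich and Fornæss [DF1].

**Lemma 3.3.** *Let $x_0\in M$. For $L$ large, the functions $s=-\log(-\rho)+L|z-x_0|^2$ and $\lambda=-e^{-s/4}$ are plurisubharmonic on $\Omega$ near $x_0$. The function $\lambda$ is negative on $\Omega$ and extends continuously by $0$ to $M$.*

*Proof.* Pseudoconvexity gives $\partial\bar\partial\rho(v,\bar v)\ge-C|v|\,(|\rho||v|+|\partial\rho(v)|)$ near $x_0$. Put $a=|\partial\rho(v)|/|\rho|$. For $L$ large and $|z-x_0|^2\le1/L$,
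$$\partial\bar\partial s(v,\bar v)\ge a^2-Ca|v|+(L-C)|v|^2\ge\tfrac12(a^2+L|v|^2)\ge\tfrac14|\partial s(v)|^2 .$$
Both claims of plurisubharmonicity follow. ∎

Balls centered at $x_0$ will always be so small that Lemma 3.3 holds near their closures.

**Proposition 3.4.** *Let $B$ be a ball centered at $x_0\in M$, let $1\le d\le n$, and let $g$ be a closed smooth $(0,N-d)$-form near $\bar B$, supported in $Z$. Suppose that $\psi$ is smooth and $d$-subharmonic near $M\cap\bar B$, for some constant metric, and that*
$$\psi(x_0)>0,\qquad\psi<0\ \text{ on } M\cap\partial B\cap\operatorname{supp}g .$$
*Then the germ of $g$ at $x_0$ is exact in $\mathcal F^*_{x_0}$.*

*Proof.* Let $G$ be a compact neighborhood of $M\cap\bar B$ in the domain of $\psi$. The two compact sets
$$Z\cap\bar B\cap\partial G,\qquad G\cap\partial B\cap\operatorname{supp}g\cap\{\psi\ge0\}$$
lie in $\Omega$. So $\psi+t\lambda<0$ on both, for $t$ large. Define $\Psi=\gamma(\psi+t\lambda)$ on $Z\cap\bar B\cap G$, and $\Psi=0$ on the rest of $Z\cap\bar B$.

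This function is continuous on $Z\cap\bar B$, and smooth and $d$-subharmonic on $\Omega\cap B$. It is positive at $x_0$ and vanishes near $\partial B\cap\operatorname{supp}g$. Choose $\chi\in C_0^\infty(B)$ equal to $1$ near $x_0$ and near $\operatorname{supp}\Psi\cap\operatorname{supp}g$. Lemma 2.2 applies to $\chi g$. ∎

## §4 Maximum sets in a pseudoconvex hypersurface

Let $1\le d\le n$. A locally closed set $S\subset\mathbb C^N$ is a *$d$-maximum set* if the following holds for every $x\in S$: whenever the complex Hessian of a smooth function $\psi$ has at least $N-d+1$ positive eigenvalues at $x$, the restriction $\psi|_S$ does not have a local maximum at $x$.

Up to a shift of index, this notion is due to Słodkowski [Sł]. Complex submanifolds of dimension $d$ are examples. A $d$-maximum set is a $d'$-maximum set for all $d'\le d$.

**Lemma 4.1.** *Let $S\subset M$ be a $d$-maximum set and let $x\in S$.*

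*(i) If $S$ lies near $x$ in a smooth submanifold $Y\subset M$, then $\dim_{\mathbb C}(H_xY\cap K_x)\ge d$. In particular $\dim_{\mathbb C} K_x\ge d$.*

*(ii) If $\dim_{\mathbb C} K_x=d$, and $f$ is a smooth real function such that $f|_S$ has a local maximum at $x$, then $df$ vanishes on $K_x$.*

*Proof.* (i) Otherwise some complex subspace $E$ of dimension $N-d+1$ meets $H_xY\cap K_x$ only in $0$. The Levi form is positive definite on $E\cap H_xY$. Let $\rho_1,\dots,\rho_m$ be defining functions of $Y$. For $A$ large, $\rho+A\sum\rho_i^2$ has positive definite complex Hessian on $E$ at $x$. It vanishes on $S$ near $x$, a contradiction.

(ii) We may take $f(x)=0$. If the claim fails, $K_x\cap\ker\partial f$ has dimension $d-1$. Let $E$ be a complement to it in $\mathbb C^N$. The Levi form is positive definite on $E\cap H_xM\cap\ker\partial f$. Taking first $A$ and then $A'$ large, we find that
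$$f+A\rho+A'(\rho^2+f^2)$$
has positive definite complex Hessian on $E$ at $x$. Its restriction to $S$ is $f+A'f^2$, which has a local maximum at $x$. This is again a contradiction. ∎

Let $\vartheta$ be the tautological form on the characteristic bundle $H^0M$. At a nonzero $\xi\in H^0_xM$, the space $\ker\vartheta\cap\ker d\vartheta$ projects isomorphically onto $K_x$. Following [HN, §4], a nonzero covector $\xi_0$ is *regular* if it lies on a submanifold whose tangent spaces are contained in these spaces, with equality at $\xi_0$.

**Proposition 4.2.** *Let $\dim_{\mathbb C} K_{x_0}=d\ge1$. The following are equivalent:*

*(a) $x_0$ lies in a $d$-maximum set $S\subset M$;*

*(b) $x_0$ lies in a complex submanifold $A\subset M$ of dimension $d$;*

*(c) the nonzero characteristic covectors at $x_0$ are regular.*

*Proof.* Clearly (b) implies (a), and (c) implies (b) by [HN, Lemma 4.5].

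Near $x_0$, the eigenvectors for the $d$ smallest Levi eigenvalues span a smooth complex subbundle $\mathcal K\subset HM$. It coincides with $K_x$ on the set $\Sigma=\{\dim K_x=d\}$. Let $\theta$ be a nonvanishing real characteristic form, and put $\omega=d\theta$. For sections $X,Y$ of $\mathcal K$ and any vector field $T$ on $M$,
$$0=X\omega(Y,T)-Y\omega(X,T)+T\omega(X,Y)-\omega([X,Y],T)+\omega([X,T],Y)-\omega([Y,T],X). \tag{4.1}$$
The Levi form on $\mathcal K$ is semidefinite and vanishes on $\Sigma$, so it vanishes there to second order. Hence $T\omega(X,Y)=0$ on $\Sigma$.

Assume (a), and shrink $M$ so that $S$ is closed. By Lemma 4.1, $S\subset\Sigma$, and the sections of $\mathcal K$ are orthogonal to every exterior normal of $S$. By Bony's theorem [Bo], their flows preserve $S$. Their orbit $O$ through $x_0$ is therefore contained in $S$. It is an immersed submanifold to which $\mathcal K$ is tangent [Su].

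Evaluate (4.1) on $O$, with $T$ a section of $HM$. The first two terms vanish, since $\omega(X,T)=\omega(Y,T)=0$ along $O$. The three brackets lie in $HM$ at points of $\Sigma$, so the last two terms vanish as well. Thus $[X,Y]\in\mathcal K$ along $O$. The Frobenius theorem on $O$ gives a leaf through $x_0$. Its tangent spaces are complex, so it is a complex submanifold. This proves (b).

Finally assume (b). Near $x_0$ we have $A\subset\Sigma$ and $TA=\mathcal K|_A$. Choose a vector field $R$ with $\theta(R)=1$ and put $\alpha=\omega(R,\cdot)$. Along $A$, sections $X$ of $\mathcal K$ satisfy
$$\omega(X,\cdot)=-\alpha(X)\theta,\qquad\theta([X,R])=\alpha(X).$$
So for $T=R$ the last two terms of (4.1) cancel, and what remains says that $\alpha|_A$ is closed (compare [BS]). Write $\alpha|_A=da$. In the fiber coordinate $t$ we have $\vartheta=t\theta$ and $d\vartheta=dt\wedge\theta+t\omega$. For $c\ne0$, the section $t=ce^a$ over $A$ is therefore tangent to $\ker\vartheta\cap\ker d\vartheta$. This proves (c). ∎

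**Proposition 4.3.** *Let $M$ be real analytic, and suppose that it contains no germ of a $d$-dimensional complex variety at $x_0$. Then a neighborhood of $x_0$ in $M$ contains no nonempty $d$-maximum set.*

*Proof.* We use two known facts. The points at which $M$ contains a $d$-dimensional complex germ form a closed set [ARS]. If an open part of $M$ contains a real analytic submanifold $Y$ with $\dim(H_yY\cap K_y)\ge d$ for all $y\in Y$, then it contains a complex variety of dimension $d$ [DF2]. By the first fact we may assume that $M$ contains no such variety.

Suppose that $S\subset M$ is a nonempty $d$-maximum set. Among the connected real analytic submanifolds $Y\subset M$ that contain a nonempty open part $S'$ of $S$, choose one of least dimension. We may take it to lie in a small coordinate patch.

No nonzero analytic function on $Y$ vanishes on $S'$. Indeed, some derivative of such a function would vanish on $S'$ and have nonzero differential at a point of $S'$. Its zero set near that point would contradict minimality.

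The condition $\dim(H_yY\cap K_y)\ge d$ is given by the vanishing of analytic minors, and it holds on $S'$ by Lemma 4.1. It therefore holds on all of $Y$, which contradicts the second fact. ∎

The last lemma of this section is a variant of Rossi's local maximum principle.

**Lemma 4.4.** *Suppose that $x_0\in M$ lies in no $1$-maximum set contained in $M$, and let $B$ be a ball centered at $x_0$. Then there is a smooth plurisubharmonic $\psi$ near $M\cap\bar B$ with $\psi(x_0)>\max_{M\cap\partial B}\psi$.*

*Proof.* Let $\mathcal P$ be the class of smooth plurisubharmonic functions near $M\cap\bar B$. Let $S$ be the set of $x\in M\cap B$ with $\psi(x)\le\max_{M\cap\partial B}\psi$ for all $\psi\in\mathcal P$. It suffices to show that $S$ is a $1$-maximum set.

If it is not, there are $y\in S$, a ball $B'\Subset B$ about $y$, and a smooth plurisubharmonic $\phi$ near $\bar B'$, with $\phi(y)>0$ and $\phi<0$ on $S\cap\partial B'$. The compact set $E=M\cap\partial B'\cap\{\phi\ge0\}$ misses $S$. A finite sum of functions $\gamma\circ\psi_i$, with $\psi_i\in\mathcal P$, gives $\psi\in\mathcal P$ which is nonnegative, zero on $M\cap\partial B$, and positive on $E$.

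For $t$ large, $t\psi>\phi$ on $M\cap\partial B'$. Take a regularized maximum of $t\psi$ and $\phi$ in $B'$, and continue it by $t\psi$ outside. The result belongs to $\mathcal P$, vanishes on $M\cap\partial B$, and is positive at $y$. This contradicts $y\in S$. ∎

## §5 The main theorems

In all statements of this section, $M$ is a smooth pseudoconvex hypersurface in $\mathbb C^{n+1}$.

**Theorem 5.1.** *Let $0\le q\le n-1$, and assume that $\mathcal H^j=0$ on $M$ for $0\le j<q$. Then the support of every section of $\mathcal H^q$ over an open subset of $M$ is an $(n-q)$-maximum set.*

By induction on the degree we obtain:

**Corollary 5.2.** *If $M$ contains no nonempty $d$-maximum set, then $\mathcal H^j=0$ on $M$ for $0\le j\le n-d$.*

**Theorem 5.3.** *Let the Levi form have rank $q\le n-1$ at $x_0$. The following are equivalent:*

*(a) $\mathcal H^q_{x_0}\neq0$;*

*(b) $M$ contains a complex submanifold of dimension $n-q$ through $x_0$;*

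*(c) the nonzero characteristic covectors at $x_0$ are regular.*

**Theorem 5.4.** *Let $M$ be real analytic, and let $d\ge0$ be the largest dimension of a germ at $x_0$ of a complex variety contained in $M$. Then $\mathcal H^j=0$ near $x_0$ for $j<n-d$, and $\mathcal H^{n-d}_{x_0}\ne0$.*

**Theorem 5.5.** *One has $\mathcal H^j_{x_0}=0$ for all $0\le j\le n-1$ if and only if $x_0$ lies in no $1$-maximum set contained in $M$.*

We prove Theorem 5.1 first. The other three will follow once we have a way to produce cohomology.

*Proof of Theorem 5.1.* Let $S$ be the support of the section, and put $d=n-q$. Suppose that $\psi|_S$ has a local maximum at $x_0\in S$, and that the complex Hessian of $\psi$ has at least $N-d+1$ positive eigenvalues there.

Choose a constant metric for which $\mu_d(\psi)>0$ at $x_0$. Subtract a small multiple of $|z-x_0|^2$ from $\psi$, take a small ball $B$ about $x_0$, and add a suitable constant. We can then assume that $\psi$ is $d$-subharmonic near $\bar B$, and that
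$$\psi(x_0)>0,\qquad\psi<0\ \text{ on } S\cap\partial B .$$
By Lemma 3.1, we may also assume that the section is represented by a closed form $g\in\mathcal F^{q+1}(U)$, with $U\supset\bar B$. Note that $q+1=N-d$.

On $M'=(M\cap U)\setminus S$ the form $g$ is a section of the sheaf $\bar\partial\mathcal F^q$. By hypothesis and Lemma 3.1, the sequence
$$0\to\mathcal F^0\to\mathcal F^1\to\dots\to\mathcal F^q\to\bar\partial\mathcal F^q\to0$$
is exact. As the $\mathcal F^j$ are fine, it remains exact on sections over $M'$. So $g=\bar\partial h$ on a neighborhood of $M'$ in $\mathbb C^N$, with $h$ smooth and supported in $Z$.

The compact set $E=M\cap\partial B\cap\{\psi\ge0\}$ lies in $M'$. Let $\chi$ be a cutoff function supported in that neighborhood, equal to $1$ near $E$ and to $0$ near $x_0$. The form
$$g_1=g-\bar\partial(\chi h)$$
is closed, is supported in $Z$, and vanishes near $E$. Hence $\psi<0$ on $M\cap\partial B\cap\operatorname{supp}g_1$.

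By Proposition 3.4, $g_1$ is exact in $\mathcal F^*_{x_0}$. Since $g_1=g$ near $x_0$, the section vanishes at $x_0$. This contradicts $x_0\in S$. ∎

The next proof uses descent in a Koszul complex, a device familiar from [ES].

**Proposition 5.6.** *(i) If $M$ contains a germ at $x_0$ of a complex variety of dimension $d\ge0$, then $\mathcal H^j_{x_0}\ne0$ for some $j\le n-d$.*

*(ii) If $x_0$ lies in a $1$-maximum set $S\subset M$, then $\mathcal H^j_{x_0}\neq0$ for some $j\le n-1$.*

*Proof.* Put $c=N-d$ in case (i) and $c=N-1$ in case (ii). By Lemma 3.1, it suffices to derive a contradiction from
$$\mathcal H^j(\mathcal F)_{x_0}=0\qquad(0\le j\le c). \tag{5.1}$$
Take $x_0=0$ and small balls $U_k=\{|z|<kr\}$. Let $\nu$ be the inner normal at $0$, so that $(Z\cap\bar U_3)+t\nu\subset\Omega$ for small $t>0$.

Given $f_1,\dots,f_m\in\mathcal O(U_1)$, consider $(0,*)$-forms with values in the exterior algebra on $e_1,\dots,e_m$. The $e_k$ anticommute with the $d\bar z_i$. Set
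$$\delta=\sum f_k\,e_k\wedge{},\qquad\nabla=\bar\partial+\delta,$$
so that $\nabla^2=0$. We make three observations.

1. *There is a neighborhood $V$ of $0$, independent of $f$, on which every $\nabla$-closed element with coefficients in $\bigoplus_{j\le c}\mathcal F^j(U_1)$ is $\nabla$-exact.* The component of highest form degree is $\bar\partial$-closed. By (5.1) and Lemma 3.2 it equals $\bar\partial\beta$ on a fixed smaller neighborhood. Subtracting $\nabla\beta$ lowers the form degree. After $c$ steps the remainder is holomorphic and supported in $Z$, so it is zero.

2. *If a holomorphic element is $\nabla$-exact near a point, it is $\delta$ of a holomorphic germ there.* Apply the same descent to its primitive, using Dolbeault's lemma.

3. *Off $\{f=0\}$, every $\nabla$-closed element $a$ equals $\nabla b$ for some $b$.* Let $\iota$ be contraction with $\bar f/|f|^2$. The operator $P=\nabla\iota+\iota\nabla$ is the identity plus a nilpotent bundle map, and it commutes with $\nabla$. Take $b=\iota P^{-1}a$.

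Now suppose that $\{f=0\}\subset\Omega$, and let $a$ be holomorphic, $\delta$-closed and of degree $k$. Let $\chi\in C^\infty(U_1)$ be $0$ near $\{f=0\}$ and $1$ near $U_1\setminus\Omega$. Then
$$\alpha=a-\nabla(\chi b) \tag{5.2}$$
is $\nabla$-closed and supported in $\Omega$, and its components have form degree at most $k$.

*Case (i).* Let $f$ generate the ideal of the variety at $0$. This ideal has depth $c$, so the Koszul complex has nonzero cohomology in degree $c$ [E, Theorem 17.4]. Let $a$ represent a nonzero class. We may assume that $f$ and $a$ are holomorphic on $U_3$, and that $\{f=0\}\subset M$ there.

Translate $f$ and $a$ by $t\nu$, with $t$ so small that $t\nu\in V$. The zero set now lies in $\Omega$. By (5.2) and observations 1 and 2, the translated class vanishes at $t\nu$. This is a contradiction.

*Case (ii).* We may assume that $S$ is closed in $U_3$. For $t$ small put $y=t\nu\in V$, and take $f=z-y$ and $a=e_1\wedge\dots\wedge e_N$. Then $a$ is not $\delta$-exact at $y$. In (5.2), choose $\chi$ so that $\alpha$ has compact support in a small ball about $y$ contained in $\Omega$.

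Let $\alpha_N$ be the component of form degree $N$; it is scalar valued. Since $\nabla\alpha=0$, each $(z_k-y_k)\alpha_N$ is $\bar\partial$ of a form with compact support in that ball. Put $D=\Omega\cap U_3$. It follows that, for some constant $\kappa$,
$$\int F\,\alpha_N\wedge dz=\kappa F(y)\qquad(F\in\mathcal O(D)).$$

Let $E=(S+t\nu)\cap\partial U_2\subset D$. The maximum property, applied to $|F|^2+\varepsilon|z|^2$, gives $|F(y)|\le\max_E|F|$. So evaluation at $y$ is represented by a measure on $E$. Convolving this measure with a radial mollifier, we obtain a smooth $(0,N)$-form $\mu$, compactly supported in $D\setminus\bar U_1$, with $\int F\mu\wedge dz=F(y)$.

The open set $D$ is pseudoconvex, and $\alpha_N-\kappa\mu$ annihilates $\mathcal O(D)$. By Serre duality, $\alpha_N-\kappa\mu=\bar\partial\eta$ with $\eta$ smooth and compactly supported in $D$. On $U_1$ the element $\alpha-\nabla\eta$ then has form degree at most $N-1=c$. By observations 1 and 2, $a$ is $\delta$-exact at $y$, a contradiction. ∎

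*Proof of Theorem 5.3.* Near $x_0$ we have $\dim K_x\le n-q$. By Lemma 4.1 and Corollary 5.2, $\mathcal H^j=0$ near $x_0$ for $j<q$.

If (a) holds, choose a local section of $\mathcal H^q$ that is nonzero at $x_0$. By Theorem 5.1 its support is an $(n-q)$-maximum set through $x_0$, and Proposition 4.2 gives (b). Conversely, (b) implies (a) by Proposition 5.6(i). The equivalence of (b) and (c) is part of Proposition 4.2. ∎

*Proof of Theorem 5.4.* If $d<n$, Proposition 4.3 shows that there is no nonempty $(d+1)$-maximum set in $M$ near $x_0$. By Corollary 5.2, $\mathcal H^j=0$ there for $j<n-d$. For every $d$, Proposition 5.6(i) then gives $\mathcal H^{n-d}_{x_0}\ne0$. ∎

*Proof of Theorem 5.5.* One direction is Proposition 5.6(ii). For the other, represent a class in $\mathcal H^j_{x_0}$, $j\le n-1$, by a closed form $g\in\mathcal F^{j+1}(U)$, and take a ball $B\Subset U$ centered at $x_0$. Up to an additive constant, the function of Lemma 4.4 satisfies the hypotheses of Proposition 3.4 with $d=n-j$. So the class is zero. ∎

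## §6 Examples

**1.** Let $f:(\mathbb C^n,0)\to(\mathbb C^m,0)$ be holomorphic, and let
$$M=\{\operatorname{Im}w=|f(z)|^2\}.$$
By the maximum principle, an irreducible variety in $M$ through $0$ lies in $\{w=0,\ f=0\}$. So the first degree of failure at $0$ is the codimension of $f^{-1}(0)$ in $\mathbb C^n$. For $n=3$ and $f=(z_1,\,z_2^2-z_3^3)$, the lemma holds in degree $1$ and fails in degree $2$, although the Levi form has rank $1$ at $0$.

The hypersurface $|z_1|^2+|z_2|^2+|z_3|^{2m}=1$, with which [HN] closes, contains no complex curve. By Theorem 5.4 the lemma holds on it in degree $1$ at every point.

**2.** Let $n\ge2$, let $\varphi$ be smooth and subharmonic on $\mathbb C$, and let
$$M=\{(z,\zeta,w)\in\mathbb C^{n-1}\times\mathbb C\times\mathbb C:\ \operatorname{Im}w=|z|^2+\varphi(\zeta)\}.$$
By Theorem 5.3, the lemma fails in degree $n-1$ at $(z,\zeta,w)$ exactly when $\varphi$ is harmonic near $\zeta$. It thus holds everywhere if the zero set of $\Delta\varphi$ is nowhere dense, however large its measure. We also see that the set of points of failure need not be closed.

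**3.** Suppose that $M$ has property $(P_d)$. That is, near each compact subset of $M$ there are smooth functions $0\le\phi\le1$ with $\mu_d(\phi)$ arbitrarily large. Testing with $\phi-2|z-x|^2/r^2$ on a ball of radius $r$ shows that $M$ contains no nonempty $d$-maximum set. So $\mathcal H^j=0$ for $j\le n-d$.

The boundary of a bounded convex domain has $(P_d)$ if and only if it contains no complex variety of dimension $d$ [FS]. On a smooth such boundary, therefore, $\mathcal H^0,\dots,\mathcal H^{n-d}$ all vanish if and only if there is no such variety.

**4.** By Stolzenberg's example, there is a compact set $Y\subset\mathbb C^2$ whose polynomial hull $X$ is larger than $Y$ and contains no analytic disc. By Rossi's principle, $X\setminus Y$ is a $1$-maximum set. There is a smooth plurisubharmonic $\varphi\ge0$ that vanishes exactly on $X$ and is strictly plurisubharmonic elsewhere. For these facts see [St]. Let
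$$M=\{(\zeta,z,w)\in\mathbb C\times\mathbb C^2\times\mathbb C:\ \operatorname{Im}w=|\zeta|^2+\varphi(z)\}.$$
A complex curve in $M$ is tangent to the Levi kernel, so it would project to a nonconstant curve in $X$. Hence there is none. As the Levi rank is at least $1$, Lemma 4.1 and Proposition 4.2 exclude $2$-maximum sets, and so $\mathcal H^0=\mathcal H^1=0$.

By Theorem 5.5, the lemma fails in degree $2$ at every point $(0,z,0)$ with $z\in X\setminus Y$. Maximum sets therefore cannot be replaced by varieties in the smooth case.

## §7 The Poincaré lemma without an embedding

Now let $M$ be an abstract smooth CR manifold of CR dimension $n$ and CR codimension $1$. It satisfies $Y(q)$ at $x_0$ if its Levi form there has either at least $\max(q+1,n-q+1)$ eigenvalues of one sign, or at least $\min(q+1,n-q+1)$ eigenvalues of each sign.

**Theorem 7.1.** *If $2\le q\le n-2$ and $M$ satisfies $Y(q)$ at $x_0$, then the Poincaré lemma for $\bar\partial_M$ holds at $x_0$ for smooth $(p,q)$-forms, for every $p$.*

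We use two published theorems.

(C) *Catlin* [C2]. Suppose that the Levi form at $x_0$ has at least three eigenvalues of one sign. Then a neighborhood of $x_0$ in $M$ is the boundary of a manifold $Z$ with an integrable almost complex structure, smooth up to the boundary, that induces the given CR structure. The manifold $Z$ lies on the side from which these eigenvalues are positive. If there are three eigenvalues of each sign, $M$ is embeddable near $x_0$.

(K) *Kohn* [FK], [KN]. Let $\bar D$ be a compact manifold with boundary, of real dimension $2N$, with an integrable almost complex structure smooth up to the boundary. Suppose that the Levi form of $\partial D$ has at least $N-q$ positive eigenvalues everywhere. If a $(p,q)$-form smooth on $\bar D$ has a square integrable $\bar\partial$-primitive, then it has one smooth on $\bar D$.

Theorem (K) concerns a boundary value problem on $\bar D$. Its proof uses no complex structure outside $\bar D$; compare [C1], [HJ].

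*Proof of Theorem 7.1.* In the second alternative of $Y(q)$ there are three eigenvalues of each sign. Then $M$ is embeddable by (C), and [AH], [N] apply.

In the first alternative put $m=\min(q,n-q)$ and $N=n+1$. There are at least $n-m+1\ge3$ eigenvalues of one sign. Realize the manifold given by (C) as $Z=\{\rho\le0\}$ in a neighborhood $W$ of $x_0=0$ in $\mathbb R^{2N}$. Extend its almost complex structure $J$ smoothly to $W$.

Replace $\rho$ by $\rho+A\rho^2$, with $A$ large, and shrink $W$. The complex Hessian of $\rho$ at $0$ now has at least $N-m+1$ positive eigenvalues. So we can choose $J(0)$-linear coordinates $z$ in which $\mu_m(\rho)>0$ at $0$ for the Euclidean metric.

Near $0$ the form $i\partial\bar\partial|z|^2$, computed with $J$, defines a Kähler metric on $\Omega$. It is smooth up to $M$ and Euclidean at $0$. After shrinking $W$ we are in the setting of §2. Moreover, for some $\varepsilon>0$, the function $\rho-\varepsilon|z|^2$ is $m$-subharmonic on $\Omega$.

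Let $f$ be a $\bar\partial_M$-closed $(p,q)$-form near $0$. We first extend it to a form $\tilde f$ on $Z$ with $\bar\partial\tilde f$ flat on $M$. Any extension satisfies
$$\bar\partial\tilde f=\rho^k\alpha+\rho^{k-1}\bar\partial\rho\wedge\beta \tag{7.1}$$
with $k=1$. If (7.1) holds, subtracting $\rho^k\beta/k$ from $\tilde f$ gives $\bar\partial\tilde f=\rho^k\alpha'$. Then $\bar\partial^2=0$ forces $\bar\partial\rho\wedge\alpha'=0$ on $M$, which is (7.1) for $k+1$. Borel's lemma completes the construction.

Extend $g=\bar\partial\tilde f$ by zero outside $Z$. Take a small ball $B=\{|z|<r\}$, and $\chi\in C_0^\infty(B)$ equal to $1$ for $|z|\le r/2$. The function
$$\Psi=\gamma\big(\rho+\varepsilon(r^2/4-|z|^2)\big)$$
is $m$-subharmonic on $\Omega\cap B$, is positive near $0$, and vanishes on $Z\cap\{|z|\ge r/2\}$. The function $-\log(-\rho)$ is also $m$-subharmonic.

Since $n-q\ge m$, Lemma 2.2 applies to $\chi g$ with $d=n-q$. It gives a neighborhood $V$ of $0$ and a smooth $h$, flat on $M$, with $\bar\partial h=g$ on $V$. Thus $F=\tilde f-h$ is $\bar\partial$-closed on $Z\cap V$ and induces $f$ on $M\cap V$.

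Choose $\delta>0$ with $\{|z|\le2\delta\}\subset V$, and set
$$\tilde\rho=\rho+A\gamma(|z|^2-\delta^2),\qquad D=\{|z|<2\delta,\ \tilde\rho<0\}.$$
For almost every large $A$, Sard's theorem shows that $D$ has smooth boundary, and $\bar D\subset Z\cap\{|z|<2\delta\}$. The boundary $\partial D$ agrees with $M$ for $|z|<\delta$.

We have $\mu_m(\tilde\rho)>0$ on $\bar D$. Hence $-\log(-\tilde\rho)$ is an $m$-subharmonic exhaustion of $D$. Also, the Levi form of $\partial D$ has at least $n-m+1\ge N-q$ positive eigenvalues.

As $q\ge m$, Lemma 2.1 with $\phi=C|z|^2$ gives a square integrable primitive of $F$ on $D$. By (K) there is a primitive $u$ smooth on $\bar D$. Its restriction to $M\cap\{|z|<\delta\}$ solves $\bar\partial_Mu=f$. ∎

**Example.** Let the Levi form have signature $(n-1,1)$, with $n\ge4$. There are such structures that cannot be locally embedded [JT]. They all satisfy $Y(q)$ for $2\le q\le n-2$, so the Poincaré lemma holds on them in each of these degrees.

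We close with the limits of these results. On a smooth pseudoconvex hypersurface, a $d$-maximum set forces a failure in some degree $\le n-d$ when $d=1$, when $d=n$, and when $M$ is real analytic. We have not proved this in general for $1<d<n$. Nor do we describe the degrees above the first failure. Theorem 7.1 omits $q=1$ and $q=n-1$. There the hypothesis is $Y(1)$, which is tied to the embedding problem itself [BHN2].
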